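\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Lip}{\operatorname{Lip}}

\title{A nonlinear stochastic heat flow from the critical\\ 2D stochastic heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional nonlinear stochastic heat equation, with noise correlated on a scale $\eps$, in the critical window of noise strengths. The nonlinearity has Lipschitz constant one and satisfies $\sigma(u)=u-\lambda u^2+o(u^2)$ near zero. We show that, from initial data of size $(\log\eps^{-1})^{-3}$, the normalized solution converges in law to a measure-valued process. The limit is universal: it retains only $\lambda$, the position in the window, and the initial profile. For $\lambda>0$ it depends nonlinearly on its initial condition, and it differs from the critical 2D stochastic heat flow of every parameter. For smaller initial data, the nonlinear equation converges to the stochastic heat flow itself.
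\end{abstract}

\section{Introduction}

Let $\sigma:[0,\infty)\to[0,\infty)$ satisfy
\begin{equation}\label{eq:sigma}
\Lip(\sigma)=1,\qquad \sigma(u)=u-\lambda_0u^2+o(u^2)\quad\text{as }u\downarrow0.
\end{equation}
Necessarily $\lambda_0\ge0$. Examples are $u/(1+u)$, $1-\e^{-u}$ and $u(1-u)_+$. We consider the problem
\begin{align}
\dif u_\eps(t,x)&=\tfrac12\Delta u_\eps(t,x)\,\dif t+\beta\,\sigma(u_\eps(t,x))\,\dif W^\eps(t,x),\qquad t>0,\ x\in\R^2;\label{eq:spde}\\
u_\eps(0,x)&=\eta_\eps\,\mu_\eps(x).\label{eq:ic}
\end{align}
The noise $\dif W^\eps$ is a space-time white noise convolved in space with $\eps^{-2}\varrho(\cdot/\eps)$, where $\varrho$ is a smooth even probability density that is either Gaussian or compactly supported. We write $R=R_\eps$ for its spatial covariance and $G_t$ for the heat kernel of $\frac12\Delta$. The noise strength $\beta=\beta_\eps$ lies in the critical window: for a fixed $\vartheta\in\R$,
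\begin{equation}\label{eq:window}
\beta^{-2}=L-\vartheta+o(1),\qquad L:=\int_0^1(G_{2\rho}*R*R)(0)\,\dif\rho=\frac{\log\eps^{-1}}{2\pi}+O(1).
\end{equation}
For bounded nonnegative initial data, \eqref{eq:spde} has a unique mild solution, which is nonnegative and has moments of all orders \cite{Dal99,CH19}.

The linear case $\sigma(u)=u$ has a phase transition at $\hat\beta:=\lim\beta\sqrt{\log\eps^{-1}}=\sqrt{2\pi}$. Below it the one-point statistics are log-normal and the macroscopic fluctuations are small and Gaussian \cite{CSZ17}. In the window \eqref{eq:window} the moments converge \cite{BC98,CSZ19,GQT21}, and the solution converges to a random measure, the \emph{critical 2D stochastic heat flow} (SHF). Caravenna, Sun and Zygouras \cite{CSZ23} constructed the SHF from directed polymers, and Tsai \cite{Tsa24} characterized it axiomatically and proved the convergence for the mollified equation. Its logarithm has recently been renormalized as well \cite{KPZ26}.

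Dunlap and Gu \cite{DG22} began the study of nonlinear $\sigma$. For $\hat\beta\Lip(\sigma)<\sqrt{2\pi}$, they described the limiting pointwise statistics by a forward-backward SDE. Dunlap and Graham \cite{DGa} extended this to a larger subcritical class, and Gaussian fluctuations were established in \cite{Tao24,DGb}. Long-range noises are treated in \cite{DHL25,CD26}. Throughout the subcritical regime of \cite{DG22,DGa}, the macroscopic limit of $u_\eps$ is the solution of the deterministic heat equation. At criticality, the methods behind the SHF use chaos expansions or closed moment equations, and so rest on linearity. Drillick, Hou and Parekh \cite{DHP26} ask whether a nonlinear equation can converge to the SHF. One may also ask whether the nonlinearity can \emph{survive}, giving a continuum limit that is both random and nonlinear.

We answer both questions affirmatively, at the endpoint $\hat\beta\Lip(\sigma)=\sqrt{2\pi}$ of the range in \cite{DG22}. Which alternative occurs depends on the size of the initial data. We assume that
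\begin{equation}\label{eq:data}
0\le\mu_\eps\le A,\qquad \mu_\eps\to\mu\text{ weak-}*,\qquad \sup_\eps\eta_\eps L^3<\infty,\qquad \lambda_0\eta_\eps L^3\to\lambda,
\end{equation}
with $\mu_\eps$ deterministic and $\eta_\eps>0$, and we put $v_\eps=u_\eps/\eta_\eps$. The main case is $\eta_\eps=L^{-3}$, for which $\lambda=\lambda_0$. Let $\mathcal M$ be the space of measures $\nu$ on $\R^2$ such that $\e^{-|x|}\nu(\dif x)$ is finite, with the topology of weak convergence of these finite measures.

\begin{thm}\label{thm:main}
Assume \eqref{eq:sigma}--\eqref{eq:data}. As $\eps\downarrow0$, the process $(v_\eps(t,x)\,\dif x)_{t\ge0}$ converges in law in $C([0,\infty),\mathcal M)$. The law of the limit $X=X^{\vartheta,\lambda,\mu}$ depends only on $\vartheta$, $\lambda$ and $\mu$. For $c,r>0$,
\begin{equation}\label{eq:scaling}
cX^{\vartheta,\lambda,\mu}\overset{\mathrm{law}}{=}X^{\vartheta,\lambda/c,c\mu},\qquad
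\big(r^{-1}X^{\vartheta,\lambda,\mu}_{rt}(\sqrt r\,\cdot)\big)_{t\ge0}\overset{\mathrm{law}}{=}X^{\vartheta+\frac{\log r}{4\pi},\,\lambda,\,\mu(\sqrt r\,\cdot)}.
\end{equation}
\end{thm}

For $\lambda=0$ the limit is the SHF; see Section~\ref{sec:linearcase}. Our second theorem shows that for $\lambda>0$ it is a different object. Define
\[
K(\tau)=\frac1{4\pi}\log\frac1\tau,\qquad
\mathsf g(t)=4\pi\int_0^\infty\frac{\e^{(4\pi\vartheta-\gamma_{\mathrm E})w}\,t^{w-1}}{\Gamma(w)}\,\dif w,
\]
where $\gamma_{\mathrm E}$ is Euler's constant. The function $\mathsf g$ is positive and locally integrable, with Laplace transform $\big(\frac{\log s+\gamma_{\mathrm E}}{4\pi}-\vartheta\big)^{-1}$ for large $s$. It governs the second moment of the SHF \cite{BC98,CSZ19}.

\begin{thm}\label{thm:nonlinear}
Let $\mu\equiv\alpha>0$. For every $t>0$ the renormalized third moment
\[
\mathcal T(t)=\lim_{\tau\downarrow0}K(\tau)^{-3}\,\E\big(G_\tau*X_t(0)\big)^3
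\]
exists, and $\mathcal T(t)\sim\alpha^3K(t)^{-3}$ as $t\downarrow0$. For $\phi\in C_c^\infty(\R^2)$,
\begin{equation}\label{eq:variance}
\Var\langle X_t,\phi\rangle=\int_0^t\gamma(s)\|G_{t-s}*\phi\|_{L^2}^2\,\dif s,\qquad
\gamma(t)=\int_0^t\mathsf g(t-s)\big[\alpha^2-2\lambda\mathcal T(s)\big]\,\dif s.
\end{equation}
If $\lambda>0$, then the law of $X/\alpha$ depends on $\alpha$, and the law of $X$ differs from that of $X^{\vartheta',0,\alpha}$ for every $\vartheta'\in\R$.
\end{thm}

Thus the two-body interaction of the SHF is supplemented by a three-body term, which couples the second moment to the third. To our knowledge, $X$ is the first scaling limit of the 2D nonlinear equation \eqref{eq:spde} in the literature that is both random and nonlinear. We construct it from bounded initial densities. We do not address singular initial measures or an intrinsic martingale problem for $X$.

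\subsection{The critical amplitude}

Here is a heuristic for the exponent $3$; it is not used in the proofs. Let $H(K,b)$ be the effective noise variance on the time scale $\tau$, where $K=K(\tau)$, when the field averaged on that scale equals $b$. Up to normalization this is the squared decoupling function of \cite{DG22}, and it obeys $-\partial_KH=\frac12H\partial_b^2H$. The critical linear equation corresponds to $H=b^2/K$. Linearizing about this solution, a perturbation $b^n$ carries the factor $K^{-1-n(n-1)/2}$. Hence the first nonlinear correction reads
\begin{equation}\label{eq:heuristic}
H(K,b)\approx\frac{b^2}{K}-\frac{2\lambda b^3}{K^4}\approx\frac{b^2}{K+2\lambda b/K^2}.
\end{equation}
On the microscopic scale $K\approx L$, the equation for $v_\eps$ has $H\approx(b^2-2\lambda_0\eta_\eps b^3)/L$. The two expressions match when $\eta_\eps\asymp L^{-3}$. Formula \eqref{eq:heuristic} suggests viewing $X$ as an SHF whose local parameter is $\vartheta-2\lambda K^{-2}G_\tau*X$, in the limit $\tau\downarrow0$. This is how we will construct it.

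The expansion cannot be justified by integer moments. The fourth moment of the linear solution is of order $L^6$, which makes the quartic term of $\sigma^2$ look as large as the cubic one. However, that moment is carried by values $v_\eps\gg L^3$, for which the Taylor expansion of $\sigma$ is no longer valid. We use the moment of order $7/2$ to separate the two terms.

\subsection{Sketch of the proof}

As in \cite{DG22}, we work with the martingale given by the mild formula and parametrize it by scale. In Section~\ref{sec:moments} we apply It\^o's formula to its square and average over a space-time box. The quadratic variation term then nearly reproduces the left side: the first carries a factor $L-K$ and the second a factor $L$. After this cancellation, the effective coupling is $1/K$ and all errors are uniform in $\eps$. This gives the bound $K^{p(p-1)/2}$ on the $p$th moment of the smoothed field, for real $p\ge3$. In Section~\ref{sec:products} the same identity shows that $L^{-1}v^2$ and $L^{-3}v^3$ can be replaced by $K^{-1}(G_\tau*v)^2$ and $K^{-3}(G_\tau*v)^3$, the former on box averages and the latter in expectation.

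In Section~\ref{sec:freezing} we compare $v_\eps$ with a process driven by the same noise, which is linear on each box of a fixed grid, with coefficient prescribed by \eqref{eq:heuristic}. At criticality, an error in the quadratic variation is amplified by a factor $L$. The discrepancy between the two equations is exactly large enough to survive this amplification. But it is the difference of two cubic terms, and these cancel by Section~\ref{sec:products}.

It remains to let $\eps\downarrow0$ in a linear equation with a space-dependent coefficient. We compute its second moments in Section~\ref{sec:twopoint}. In Section~\ref{sec:frozen} we deduce convergence in law by a Lindeberg argument over time intervals. This last idea is due to Tsai \cite{Tsa24}, following the Lindeberg principle of \cite{CSZ23}. We combine it with the device, used in \cite{DG22}, of switching off the noise for short times.

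\subsection{The linear case\label{sec:linearcase}}

If $\sigma(u)=u$ and $\varrho$ is compactly supported, then $v_\eps$ converges to the SHF started from $\mu$ \cite{Tsa24}, up to the normalization of $\vartheta$. By Theorem~\ref{thm:main}, $X^{\vartheta,0,\mu}$ is therefore the SHF. In particular, every $\sigma$ satisfying \eqref{eq:sigma} gives the SHF when $\eta_\eps\ll L^{-3}$, and by Theorem~\ref{thm:nonlinear} this threshold is sharp when $\lambda_0>0$. For the SHF and integer $p$, the moment exponent $p(p-1)/2$ was identified by Liu and Zygouras \cite{LZ24}; for related recent results see \cite{GT26,LW26}. Apart from the identification of $X^{\vartheta,0,\mu}$, we use no results about the SHF.

\section{Moment bounds\label{sec:moments}}

We take $\eps$ small throughout, and constants may depend on $\vartheta$ and $\varrho$. We write $\|\cdot\|_p$ for the norm of $L^p(\mathbf P)$, $O_p(c)$ for a random variable whose $L^p$ norm is $O(c)$, and $(\mathcal F_t)$ for the filtration of the noise. Once a scale $\tau$ is given, we put
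\[
K=K(\tau\vee\eps^2),\qquad \tau_j=4^{-j}\tau,\qquad \delta=\frac{\log4}{4\pi}.
\]

Call $v$ \emph{admissible} if it is a nonnegative mild solution of
\begin{equation}\label{eq:adm}
\dif v=\tfrac12\Delta v\,\dif t+S\,\dif W^\eps,\qquad S=\beta(1-a)v,
\end{equation}
where $a$ is a predictable field with values in $[0,1]$ and $v(0,\cdot)$ is deterministic with values in $[0,A]$. For fixed $\eps$, all moments of $v$ are bounded on bounded time intervals. Since $0\le\sigma(u)\le u$, the process $v_\eps$ is admissible. We put $D=\beta^2v^2$ and set $S=D=0$ at negative times.

For $\zeta=(t,x)$ and $\rho\ge0$, let
\[
M_\rho(\zeta)=\E[v(\zeta)\mid\mathcal F_{(t-\rho)_+}]=G_t*v(0)(x)+\int_0^{(t-\rho)_+}\!\!\int G_{t-s}(x-y)S(s,y)\,\dif W^\eps(s,y).
\]
This is a continuous martingale as $\rho$ decreases, and it equals $G_\rho*v(t-\rho)(x)$ if $\rho\le t$. By the inequality $2bb'\le b^2+b'^2$, the quadratic variation of $\iint fS\,\dif W^\eps$ is at most $\iint f^2D$. Similarly, the quadratic variation of $M_\rho(\zeta)$ has density at most
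\begin{equation}\label{eq:qv}
k(\rho)\,\kappa_\rho*D(t-\rho)(x),\qquad k(\rho)=(G_{2\rho}*R)(0),\quad \kappa_\rho=\frac{G_\rho\cdot(G_\rho*R)}{k(\rho)}.
\end{equation}
Here $\kappa_\rho$ is a probability density, $\kappa_\rho\lesssim G_\rho$, $k(\rho)\asymp(\rho+\eps^2)^{-1}$, $k(\rho)\le1/(4\pi\rho)$, and $\int_0^\tau k=L-K+O(1)$ for $\tau\le1$. By \eqref{eq:window}, we can fix $\Lambda$ independent of $\eps$ so that
\begin{equation}\label{eq:Lambda}
\beta^2\int_0^\infty\e^{-\Lambda\rho}k(\rho)\,\dif\rho\le1-\frac1L.
\end{equation}
Taking the supremum of $\e^{-\Lambda t}\E v(t,x)^2$ in the It\^o isometry gives
\begin{equation}\label{eq:L2}
\E v(t,x)^2\le LA^2\e^{\Lambda t}.
\end{equation}

A \emph{box of size $\rho$} is the product of a time interval of length $\rho$ and a square of side $\sqrt\rho$. We write $[f]_B$ for the average of $f$ over a box $B$. Given $p\ge3$ and a horizon $T$, define
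\[
m(\tau)=A\vee\sup_{s\le T,\,x}\|G_\tau*v(s)(x)\|_p,\qquad d(\tau)=\sup_B\|[D]_B\|_{p/2},
\]
where $B$ ranges over boxes of size $\tau$ in $(-\infty,T]\times\R^2$. If $\tau\le T$, it suffices to consider boxes in $[0,T]\times\R^2$. The function $m$ is nonincreasing. For $\phi\ge0$, let $\mathcal U_\rho(\phi)=\sum_B|B|\sup_B\phi$ be its upper Riemann sum for a tiling by such boxes of size $\rho$. Minkowski's inequality gives
\begin{equation}\label{eq:riemann}
\Big\|\iint\phi D\Big\|_{p/2}\le\mathcal U_\rho(\phi)\,d(\rho).
\end{equation}

\begin{prop}\label{prop:moments}
For each $p\ge3$ there are $\tau_*>0$ and $C<\infty$ with the following property. If $v$ is admissible, $\eps^2\le\bar\tau\le\tau_*$, $T\in\bar\tau\mathbf N$ and $0<\tau\le\bar\tau$, then
\[
d(\tau)\le\frac{Cm(\tau)^2}{K},\qquad m(\tau)\le C\,2^{T/\bar\tau}A\Big(\frac{K}{K(\bar\tau)}\Big)^{(p-1)/2}.
\]
\end{prop}

We first bound the two errors that arise when It\^o's formula is averaged over a box. When several admissible processes appear, they are driven by the same noise, and $m$ and $d$ denote the maxima over them.

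\begin{lem}\label{lem:errors}
Let $B\subset[0,T]\times\R^2$ be a box of size $\tau$.
\begin{enumerate}
\item Let $f\ge0$ be a random field whose averages over boxes of size $\rho$ in $(-\infty,T]\times\R^2$ have $L^{p/2}$ norm at most $d(\rho)$, for all $\rho\le\tau$. Let $\kappa'_\rho\lesssim G_\rho$ be probability densities. Then
\[
\int_0^\tau\big\|[\kappa'_\rho*f(\cdot-\rho)]_B-[f]_B\big\|_{p/2}\frac{\dif\rho}{\rho}\lesssim\sum_{j\ge0}2^{-j}d(\tau_j).
\]
\item Let $v_1,v_2$ be admissible and $h_1,h_2\in\R^2$. Let $N(t,x)=\int M^1_\rho(t,x+h_1)\,\dif M^2_\rho(t,x+h_2)$ be the It\^o integral as $\rho$ decreases from $\tau$ to $0$. Then
\[
\|[N]_B\|_{p/2}\lesssim d(\tau)^{1/2}\sum_{j\ge0}4^{-j/3}m(\tau_j).
\]
\end{enumerate}
\end{lem}

\begin{proof}
In the first part, the difference is $|B|^{-1}\iint\phi f$, where $\phi$ is a shifted and smoothed copy of $\mathbf 1_B$, minus $\mathbf 1_B$. The function $\phi$ lives on two time slabs of thickness $\rho$ and, up to Gaussian tails, within distance $\sqrt\rho$ of the lateral boundary. So $\mathcal U_\rho(|\phi|)\lesssim|B|\sqrt{\rho/\tau}$. We conclude by \eqref{eq:riemann}, since $d(\rho)\lesssim d(\tau_{j+1})$ for $\rho\in[\tau_{j+1},\tau_j]$.

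In the second part, let $N_j$ be the contribution to $[N]_B$ of $\rho\in(\tau_{j+1},\tau_j]$. Let $U_j$ be the supremum of $M_\rho^1(t,x+h_1)$ over these $\rho$ and over $(t,x)\in B$ with $t\ge\rho$. By the stochastic Fubini theorem, $N_j=\iint F_jS_2\,\dif W^\eps$ with
\[
F_j(s,y)=\frac1{|B|}\int_{\tau_{j+1}}^{\tau_j}\!\int\mathbf 1_B(s+\rho,x)M^1_\rho(s+\rho,x+h_1)G_\rho(x+h_2-y)\,\dif x\,\dif\rho .
\]
We have $0\le F_j\lesssim U_j\tau_j\tau^{-2}\chi$ for a deterministic $\chi\le1$ with $\mathcal U_\tau(\chi)\lesssim\tau^2$. The Burkholder--Davis--Gundy (BDG) and Cauchy--Schwarz inequalities give
\[
\|N_j\|_{p/2}\lesssim4^{-j}\|U_j\|_p\,d(\tau)^{1/2}.
\]
The points $(s,x)=(t-\rho,x+h_1)$ that occur in $U_j$ are covered by $O(16^j)$ boxes of size $\tau_j$ in $[0,T]\times\R^2$. On such a box, with initial time $s_0$ and spatial center $x_0$, positivity of $v_1$ gives
\[
G_\rho*v_1(s)(x)\lesssim G_{s_0+3\tau_j-s}*v_1(s)(x_0).
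\]
The right side is a martingale in $s$. Doob's inequality yields $\|U_j\|_p\lesssim16^{j/p}m(\tau_j)$. Finally, $1-2/p\ge1/3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moments}]
\emph{Step 1: the effective coupling.} Apply It\^o's formula to $M_\rho(\zeta)^2$ between $\rho=\tau$ and $\rho=0$, and average over a box $B\subset[0,T]\times\R^2$ of size $\tau$. By \eqref{eq:qv},
\[
\beta^{-2}[D]_B\le[M_\tau^2]_B+\int_0^\tau k(\rho)[\kappa_\rho*D(\cdot-\rho)]_B\,\dif\rho+2[N]_B.
\]
Since $\beta^{-2}-\int_0^\tau k=K+O(1)$, Lemma~\ref{lem:errors} gives
\begin{equation}\label{eq:key}
(K-C)d(\tau)\le m(\tau)^2+C\sum_j2^{-j}d(\tau_j)+Cd(\tau)^{1/2}\sum_j4^{-j/3}m(\tau_j).
\end{equation}
On the other hand, the BDG inequality, \eqref{eq:qv} and \eqref{eq:riemann} give
\begin{equation}\label{eq:onestep}
\Big\|\sup_{\rho\in[\tau/4,\tau]}|M_\rho(\zeta)-M_\tau(\zeta)|\Big\|_p\lesssim\big(\tau k(\tau)d(\tau)\big)^{1/2}\lesssim d(\tau)^{1/2}
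\end{equation}
whenever $t-\tau/4\le T$. Hence $m(\tau/4)\le m(\tau)+Cd(\tau)^{1/2}$.

Put $\hat m=\sup_j2^{-j/4}m(\tau_j)$ and $\hat d=\sup_j2^{-j/2}d(\tau_j)$, which are finite for fixed $\eps$. Applying the preceding inequalities at every scale $\tau_j$, we find
\[
(K-C)\hat d\le\hat m^2+C\hat d+C\hat d^{1/2}\hat m,\qquad\hat m\le m(\tau)+C\hat d^{1/2}.
\]
If $\tau_*$ is small, so that $K$ is large, it follows that $\hat m\le2m(\tau)$ and $\hat d\lesssim m(\tau)^2/K$. Substituting back, we obtain
\begin{equation}\label{eq:sharpd}
d(\tau)\le(1+CK^{-1/2})\frac{m(\tau)^2}{K},\qquad m(\tau_j)\le(1+C2^{j/4}K^{-1/2})\,m(\tau).
\end{equation}

\emph{Step 2: growth across scales.} Let $\tau\ge\eps^2$, and let $V$ be the quadratic variation of $M_\rho(\zeta)$ over $\rho\in[\tau/4,\tau]$. Choose $j\ge1$ with $2^j\asymp K^{1/4}$. On this range of $\rho$, the kernel $k(\rho)\kappa_\rho$ has total mass at most $\delta$, and its upper sum at mesh $\tau_j$ is at most $\delta+C2^{-j}$. So \eqref{eq:riemann} and \eqref{eq:sharpd} give $\|V\|_{p/2}\le(1+CK^{-1/4})\delta m(\tau)^2/K$. By It\^o's formula and H\"older's inequality,
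\[
\E M_{\tau/4}^p\le\E M_\tau^p+\tfrac{p(p-1)}2\Big\|\sup_{\rho\in[\tau/4,\tau]}M_\rho\Big\|_p^{p-2}\|V\|_{p/2}.
\]
Together with \eqref{eq:onestep}, this shows that
\[
m(\tau/4)^p\le m(\tau)^p\Big(1+\frac{p(p-1)}{2}\cdot\frac\delta K+CK^{-5/4}\Big).
\]
Each such step increases $K(\tau)$ by $\delta$. For $\tau<\eps^2$, the first inequality in \eqref{eq:onestep} gives instead $m(\tau/4)\le(1+C\sqrt\tau/\eps)m(\tau)$. Multiplying these bounds, we get $m(\tau)\lesssim m(\bar\tau)(K/K(\bar\tau))^{(p-1)/2}$.

\emph{Step 3: the largest scale.} For $s\le T$, the variable $G_{\bar\tau}*v(s)(x)$ differs from its conditional expectation given $\mathcal F_{(s-\bar\tau)_+}$ by $O_p(d(\bar\tau)^{1/2})$. Displaying the horizon in the notation, we obtain
\[
m(\bar\tau;T)\le m(\bar\tau;T-\bar\tau)+CK(\bar\tau)^{-1/2}m(\bar\tau;T).
\]
For small $\tau_*$ this gives $m(\bar\tau;T)\le2m(\bar\tau;T-\bar\tau)$, and $m(\bar\tau;0)=A$.
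\end{proof}

Until Section~\ref{sec:nonlinear} we fix an integer horizon $T$ and a power $\bar\tau$ of $1/4$ small enough for all $p\in\{3,7/2,6,12\}$. Constants may depend on $T$ and $A$.

\begin{cor}\label{cor:bounds}
For these $p$, for $\tau\le\bar\tau$, and at times in $[0,T]$,
\begin{equation}\label{eq:bounds}
m(\tau)\lesssim K^{(p-1)/2},\qquad d(\tau)\lesssim K^{p-2},\qquad\|v(t,x)\|_p\lesssim L^{(p-1)/2}.
\end{equation}
If moreover $\tau\ge\eps^2$, $|t-t'|\le\tau$, $0\le\rho\le\tau$ and $K(\rho\vee\eps^2)\le2K$, then
\begin{equation}\label{eq:incr}
\|M_\rho(t',x')-M_\tau(t,x)\|_p\lesssim K^{(p-2)/2}\Big(1+\log\frac\tau{\rho\vee\eps^2}+\frac{|x-x'|}{\sqrt\tau}\Big).
\end{equation}
\end{cor}

\begin{proof}
The bounds \eqref{eq:bounds} follow from Proposition~\ref{prop:moments}, letting $\tau\downarrow0$ for the last one. To pass from $M_\rho(t',x')$ to $M_\tau(t',x')$, sum \eqref{eq:onestep} over the intermediate scales. Next suppose $|x-x'|\le\sqrt\tau$, and let $f$ be the difference of the kernels in the stochastic integrals for $M_\tau(t',x')$ and $M_\tau(t,x)$. For $t-s\ge4\tau$ we have $|f(s,y)|\lesssim\sqrt{\tau/(t-s)}\,G_{2(t-s)}(x-y)$, so $\mathcal U_\tau(f^2)\lesssim1$. Thus the stochastic integrals differ by $O_p(d(\tau)^{1/2})$. For larger $|x-x'|$ we chain this estimate. The deterministic terms differ by at most the oscillation of $v(0,\cdot)$.
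\end{proof}

\section{Replacing products with smoothed fields\label{sec:products}}

In this section $v_1,v_2,v_3$ are admissible, and for some $C_1<\infty$ and $K_*\ge0$ their coefficients satisfy
\begin{equation}\label{eq:damping}
a_i\le C_1\big(L^{-3}v_i+L^{-1}K_*^{7/8}\big).
\end{equation}
Implicit constants do not depend on $K_*$. For $h\in\R^2$, define
\[
P_h(t,x)=v_1(t,x+\tfrac h2)v_2(t,x-\tfrac h2),\qquad\Sigma_h(t,x)=S_1(t,x+\tfrac h2)S_2(t,x-\tfrac h2),
\]
and put
\begin{equation}\label{eq:Yell}
Y=\int R(h)\Sigma_h\,\dif h,\qquad\ell=\int R(h)\big(P_h-\beta^{-2}\Sigma_h\big)\,\dif h\ge0.
\end{equation}
Since $G_\rho(y)G_\rho(y')=G_{\rho/2}(\frac{y+y'}2)G_{2\rho}(y-y')$, the covariation of $M^1_\rho(t,x+\frac h2)$ and $M^2_\rho(t,x-\frac h2)$ has density
\begin{equation}\label{eq:cov}
Q^h_\rho(t,x)=\int G_{2\rho}(h-h')R(h')\,G_{\rho/2}*\Sigma_{h'}(t-\rho)(x)\,\dif h'.
\end{equation}

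\begin{prop}\label{prop:pair}
Let $\eps^2\le\tau\le\bar\tau$ and $K\ge K_*$. Let $B\subset[0,T]\times\R^2$ be a box of size $\tau$ and let $\zeta\in\overline B$. Then both $[Y]_B$ and $L^{-1}[v_1v_2]_B$ are equal to
\[
K^{-1}M^1_\tau(\zeta)M^2_\tau(\zeta)+O_{3/2}(K^{17/18}).
\]
\end{prop}

\begin{proof}
Let $p\in\{3,7/2\}$, and let $\nu$ be either the point mass at $0$ or $R(h)\,\dif h$. Apply It\^o's formula to $M^1_\rho(t,x+\frac h2)M^2_\rho(t,x-\frac h2)$ for $\rho\in[0,\tau]$, and average over $(t,x)\in B$ and $h\sim\nu$.

By Lemma~\ref{lem:errors} and \eqref{eq:bounds}, the martingale terms are $O_{p/2}(K^{p-3/2})$. By \eqref{eq:incr}, the initial term equals $M^1_\tau(\zeta)M^2_\tau(\zeta)$ up to an error of the same order. In the covariation term, $\Sigma_{h'}$ is bounded by the mean of translates of $D_1$ and $D_2$, and $G_{2\rho}\le1/(4\pi\rho)$. So Lemma~\ref{lem:errors} lets us replace $[G_{\rho/2}*\Sigma_{h'}(\cdot-\rho)]_B$ by $[\Sigma_{h'}]_B$, at a cost $O_{p/2}(K^{p-2})$. Finally,
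\[
\int_0^\tau G_{2\rho}(h-h')\,\dif\rho=L-K+O\big(1+\big|\log(|h-h'|/\eps)\big|\big),
\]
and the error here has bounded integral against $\nu(\dif h)R(h')\,\dif h'$. Altogether,
\begin{equation}\label{eq:closure}
\int[P_h]_B\,\nu(\dif h)=M^1_\tau(\zeta)M^2_\tau(\zeta)+(L-K)[Y]_B+O_{p/2}(K^{p-3/2}).
\end{equation}
For $\nu=R(h)\,\dif h$, the left side is $\beta^{-2}[Y]_B+[\ell]_B$. Therefore
\begin{equation}\label{eq:closure2}
K[Y]_B+[\ell]_B=M^1_\tau(\zeta)M^2_\tau(\zeta)+O_{p/2}(K^{p-3/2}).
\end{equation}

We now show that $[\ell]_B$ is of lower order. Both terms on the left of \eqref{eq:closure2} are nonnegative, so the case $p=7/2$ gives $\E[\ell]_B^{7/4}\lesssim K^{35/8}$. By \eqref{eq:damping} we have $\ell\le\ell'+\ell''$, where $\ell'$ is $L^{-3}$ times a cubic expression in the fields and $\ell''=2C_1K_*^{7/8}L^{-1}\int R(h)P_h\,\dif h$. By \eqref{eq:bounds} with $p=3$,
\[
\E[\ell']_B\lesssim1,\qquad\|[\ell'']_B\|_{3/2}\lesssim K^{15/8}.
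\]
For $\xi=[\ell]_B\wedge[\ell']_B$, H\"older's inequality gives
\[
\E\xi^{3/2}\le(\E\xi)^{1/3}(\E\xi^{7/4})^{2/3}\lesssim K^{35/12}.
\]
Since $[\ell]_B\le\xi+[\ell'']_B$, we get $\|[\ell]_B\|_{3/2}\lesssim K^{35/18}$. Now \eqref{eq:closure2} with $p=3$ proves the claim for $[Y]_B$. Inserting it in \eqref{eq:closure}, with $\nu$ the point mass, proves the claim for $[v_1v_2]_B$.
\end{proof}

\begin{prop}\label{prop:triple}
Let $\eps^2\le\tau\le\bar\tau$ and $K\ge K_*$. For every $\zeta=(t,x)\in[0,T]\times\R^2$,
\[
\big|L^{-3}\,\E[v_1v_2v_3](\zeta)-K^{-3}\,\E[M^1_\tau M^2_\tau M^3_\tau](\zeta)\big|\lesssim K^{-1/18}.
\]
\end{prop}

\begin{proof}
Write $I(\tau)=\E[M^1_\tau M^2_\tau M^3_\tau](\zeta)$, so that $I(\tau)\lesssim K^3$. If $\tau\le L\eps^2$, then $K=L-O(\log L)$ and $\|v_i(\zeta)-M^i_\tau(\zeta)\|_3\lesssim L^{1/2}\log L$ by \eqref{eq:incr}. The claim follows in this case.

Suppose that $L\eps^2<\tau\le t$. By It\^o's formula, $I(\tau/4)-I(\tau)$ is the sum of
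\[
\E\int_{\tau/4}^\tau M^3_\rho(\zeta)\,Q^0_\rho(\zeta)\,\dif\rho
\]
and two analogous terms. We have $\|\int_{\tau/4}^\tau Q^0_\rho\,\dif\rho\|_{3/2}\lesssim K$. So by \eqref{eq:onestep}, replacing $M^3_\rho$ by $M^3_\tau$ costs $O(K^{3/2})$. Since $|G_{2\rho}(h')-\frac1{4\pi\rho}|\lesssim|h'|^2/\rho^2$, formula \eqref{eq:cov} gives
\[
\int_{\tau/4}^\tau Q^0_\rho(\zeta)\,\dif\rho=\int_{\tau/4}^\tau\frac{G_{\rho/2}*Y(t-\rho)(x)}{4\pi\rho}\,\dif\rho+O_{3/2}(K\eps^2/\tau).
\]
Choose $j\ge1$ with $2^j\asymp K^{1/4}$, so that $\tau_j\ge\eps^2$, and tile $[t-\tau,t-\tau/4]\times\R^2$ by boxes of size $\tau_j$. Replacing the kernel $G_{\rho/2}/(4\pi\rho)$ by its average on each box costs $O_{3/2}(2^{-j}K)$, by \eqref{eq:riemann}. Apply Proposition~\ref{prop:pair} on each box, and then use \eqref{eq:incr} to return to the point $\zeta$ and the scale $\tau$. The kernel has total mass $\delta$ and Gaussian tails, so
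\[
\int_{\tau/4}^\tau Q^0_\rho(\zeta)\,\dif\rho=\frac\delta KM^1_\tau(\zeta)M^2_\tau(\zeta)+O_{3/2}(K^{17/18}).
\]
Since $\|M_\tau^3\|_3\lesssim K$, we conclude that
\[
I(\tau/4)=\Big(1+\frac{3\delta}K\Big)I(\tau)+O(K^{2-1/18}).
\]
As $K(\tau/4)=K+\delta$, the ratio $I(\tau)/K^3$ changes by $O(K^{-1-1/18})$ in this step. Summing down to the scale $L\eps^2$ proves the claim for $\tau\le t$.

Finally, if $t<\tau$, then $I(\tau)=I(t\vee\eps^2)\le A^3$. The cases already proved, applied at the scale $t\vee\eps^2$, show that both terms in the statement are $O(K^{-1/18})$.
\end{proof}

We note for later use that, when $\tau\le t$, the constant in Proposition~\ref{prop:triple} depends on the data only through $C_1$ and the constants in Corollary~\ref{cor:bounds} for $p\in\{3,7/2\}$.

\section{Freezing the nonlinearity on boxes\label{sec:freezing}}

The process $v=v_\eps$ solves \eqref{eq:adm} with $a=\mathsf a(v)$, where $\mathsf a(b)=1-\sigma(\eta_\eps b)/(\eta_\eps b)$. By \eqref{eq:sigma} and \eqref{eq:data}, we have $0\le\mathsf a(b)\lesssim1\wedge(b/L^3)$. Moreover $|L^3\mathsf a(b)-\lambda b|/b$ is bounded, and is uniformly small on $b\le zL^3$ when $z$ and $\eps$ are small. Any admissible $v'$ satisfies $\E v'^{7/2}\lesssim L^{35/8}$, and hence $\E[v'^3;v'>zL^3]\lesssim z^{-1/2}L^{23/8}$. Using also $\mathsf a^2\le\mathsf a^{3/2}$, we obtain
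\begin{equation}\label{eq:UI}
\|L^3\mathsf a(v')-\lambda v'\|_3=o(L),\qquad\E[v'^2\mathsf a(v')^2]\lesssim L^{-1/8},
\end{equation}
uniformly on $[0,T]\times\R^2$.

Fix a power $\tau\le\bar\tau$ of $1/4$, and tile $[0,\infty)\times\R^2$ by the grid of boxes $B=[i\tau,(i+1)\tau)\times\square$ of size $\tau$. Let $\zeta_B=((i+1)\tau,x_\square)$, where $x_\square$ is the center of the square $\square$. We define $\tilde v=\tilde v_{\eps,\tau}$ to be the solution of \eqref{eq:adm}, started from $\mu_\eps$ and driven by the same noise as $v$, whose coefficient on $B$ is
\begin{equation}\label{eq:theta}
\tilde a=\frac{\theta_B}L,\qquad\theta_B=\frac{\lambda\,G_\tau*\tilde v(i\tau)(x_\square)}{K^2}\wedge K^{7/8}=\frac{\lambda\tilde M_\tau(\zeta_B)}{K^2}\wedge K^{7/8}.
\end{equation}
On each time step this is a linear equation whose coefficient is known at the start of the step. So $\tilde v$ is well defined, and it is nonnegative by the Feynman--Kac formula. Both $v$ and $\tilde v$ are admissible and satisfy \eqref{eq:damping} with $K_*=K$.

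\begin{prop}\label{prop:freeze}
For $t\le T$ and $\phi\in C_c^\infty(\R^2)$, there is a constant $C$ independent of $\tau$ such that
\[
\limsup_{\eps\downarrow0}\E\langle v_\eps(t)-\tilde v_{\eps,\tau}(t),\phi\rangle^2\le CK(\tau)^{-1/18}.
\]
\end{prop}

\begin{proof}
Here $o(1)$ refers to $\eps\downarrow0$ with $\tau$ fixed. Put $w=v-\tilde v$ and $\Theta=S-\tilde S$, both extended by zero to negative times. We write $\theta$ for the field equal to $\theta_B$ on $B$.

\emph{Step 1: the source term.} We have $\Theta=\beta\big(w-v\mathsf a(v)+\tilde v\mathsf a(\tilde v)\big)+e$, where $e=\beta\tilde v(\tilde a-\mathsf a(\tilde v))$. The first summand is at most $\beta|w|$ in absolute value, because $\Lip(\sigma)=1$. By \eqref{eq:UI} and \eqref{eq:L2}, each of $e$, $\beta v\mathsf a(v)$ and $\beta\tilde v\mathsf a(\tilde v)$ has second moment $o(1/L)$. Thus $\E\Theta^2\le\beta^2\E w^2+2\beta\E[we]+o(1/L)$. Using the first part of \eqref{eq:UI}, we get
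\begin{equation}\label{eq:source}
\E\Theta^2\le\beta^2\E w^2+\frac{2\mathcal E+o(1)}L,\qquad\mathcal E=\frac{\E[w\tilde v\theta]}L-\frac{\lambda\E[w\tilde v^2]}{L^3}.
\end{equation}

\emph{Step 2: the cancellation.} Let $B\subset[0,T]\times\R^2$ be a grid box, and let $v'$ be either $v$ or $\tilde v$. Evaluate $M'=M'_\tau$ and $\tilde M=\tilde M_\tau$ at $\zeta_B$. Since $\|\theta_B\|_3\lesssim1/K$, Proposition~\ref{prop:pair} gives
\[
L^{-1}\E\big[\theta_B[v'\tilde v]_B\big]=K^{-1}\E[\theta_BM'\tilde M]+O(K^{-1/18}).
\]
Removing the truncation in \eqref{eq:theta} changes the right side by at most
\[
\lambda K^{-3}\E\big[M'\tilde M^2;\lambda\tilde M>K^{23/8}\big]\lesssim K^{-3+35/8-23/16}=K^{-1/16}.
\]
On the other hand, Proposition~\ref{prop:triple} and \eqref{eq:incr} give, for all $\zeta\in B$,
\[
L^{-3}\E[v'\tilde v^2](\zeta)=K^{-3}\E[M'\tilde M^2]+O(K^{-1/18}).
\]
The main terms agree, so $|[\mathcal E]_B|\lesssim K^{-1/18}$. Also $[|\mathcal E|]_B\lesssim1$, by \eqref{eq:bounds}. Any box $B'$ of size $\sqrt\tau$ consists of grid boxes, apart from a boundary part covered by grid boxes of total volume $O(\tau^{1/4}|B'|)$. Hence $|[\mathcal E]_{B'}|\lesssim K^{-1/18}$ for all such $B'$ ending by time $T$.

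\emph{Step 3: the renewal inequality.} Let $f(t)$ be the supremum of $[\E\Theta^2]_{B'}$ over boxes $B'$ of size $\sqrt\tau$ that end at time $t$. As in \eqref{eq:qv},
\[
\E w(t,x)^2\le\int_0^\infty k(\rho)\,\kappa_\rho*\E\Theta^2(t-\rho)(x)\,\dif\rho.
\]
Averaging \eqref{eq:source} over $B'$ gives
\[
f(t)\le\beta^2\int_0^\infty k(\rho)f(t-\rho)\,\dif\rho+\frac{CK^{-1/18}+o(1)}L,\qquad t\le T.
\]
By \eqref{eq:Lambda}, $\sup_{t\le T}\e^{-\Lambda t}f(t)\le CK^{-1/18}+o(1)$. Finally,
\[
\E\langle w(t),\phi\rangle^2\le\int_0^t\!\int(G_{t-s}*\phi)^2\,\E\Theta^2(s,\cdot)\,\dif x\,\dif s\lesssim\sup_{s\le T}f(s).\qedhere
\]
\end{proof}

\section{The two-point function\label{sec:twopoint}}

We use the notation of Section~\ref{sec:products} with $v_1=v_2=v$.

\begin{prop}\label{prop:twopoint}
For each $\eps$, let $v$ be admissible, with a fixed bounded Lipschitz initial condition $\mu$. Suppose that $\E[P_h-\beta^{-2}\Sigma_h]$ is bounded uniformly in $\eps$, $h$, $x$ and $t\le T$. Then $\E Y$ and $\E\ell$ are bounded. If they converge weak-$*$ on $[0,T]\times\R^2$ along a subsequence, to $\gamma$ and $\bar\ell$ respectively, then almost everywhere
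\begin{equation}\label{eq:volterra}
\gamma(t)=\int_0^t\mathsf g(t-s)\,G_{(t-s)/2}*\big[(G_s*\mu)^2-\bar\ell(s)\big]\,\dif s.
\end{equation}
Along the same subsequence, $\Var\langle v(t),\phi\rangle\to\int_0^t\!\int(G_{t-s}*\phi)^2\gamma(s,\cdot)\,\dif x\,\dif s$ for $\phi\in C_c^\infty(\R^2)$.
\end{prop}

\begin{proof}
By \eqref{eq:L2}, $\E\Sigma_h\lesssim1$. It\^o's formula gives
\begin{equation}\label{eq:duhamel}
\E P_h(t,x)=G_t*\mu(x+\tfrac h2)\,G_t*\mu(x-\tfrac h2)+\int_0^t\E Q^h_\rho(t,x)\,\dif\rho.
\end{equation}
Splitting the integral at $\rho=|h|^2+\eps^2$ and using \eqref{eq:cov}, we see that $|\E P_h-\E P_0|\lesssim\log(2+|h|/\eps)$. By the hypothesis, it follows that
\begin{equation}\label{eq:flat}
\E\Sigma_h=\E Y+O\big(L^{-1}\log(2+|h|/\eps)\big).
\end{equation}
Integrate \eqref{eq:duhamel} against $R(h)$, and let $\bar k(\rho)=(G_{2\rho}*R*R)(0)$. The function $G_{2\rho}*R(h')-\bar k(\rho)$ has mean zero under $R(h')\,\dif h'$, and its absolute value has $\rho$-integral $O(1+|h'|^2/\eps^2)$. By \eqref{eq:flat}, its contribution is $O(1/L)$. Recalling \eqref{eq:Yell}, we obtain
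\[
\beta^{-2}\E Y+\E\ell-\int_0^t\bar k(\rho)\,G_{\rho/2}*\E Y(t-\rho)\,\dif\rho=(G_t*\mu)^2+o(1).
\]
Now $L=\int_0^1\bar k$, and $\bar k(\rho)$ is bounded by and converges to $1/(4\pi\rho)$. Extend all functions by zero to $t<0$ and test against $C_c^\infty((-\infty,T)\times\R^2)$. By dominated convergence, in the sense of distributions,
\begin{equation}\label{eq:logeq}
(\mathcal A-\vartheta)\gamma+\bar\ell=(G_t*\mu)^2,\qquad\mathcal Af(t)=\frac1{4\pi}\int_0^\infty\big[f(t)\mathbf 1_{\rho\le1}-G_{\rho/2}*f(t-\rho)\big]\frac{\dif\rho}\rho.
\end{equation}
The operator $\mathcal A$ is a causal convolution, with Laplace--Fourier symbol $\frac1{4\pi}(\log(s+|\xi|^2/4)+\gamma_{\mathrm E})$. So $\mathcal A-\vartheta$ is inverted by convolution with $\mathsf g(t)G_{t/2}(x)$, and \eqref{eq:volterra} follows. The statement about the variance follows from the It\^o isometry and the boundedness of $\E\Sigma_h$.
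\end{proof}

\section{The equation with a frozen coefficient\label{sec:frozen}}

Fix a grid of squares and a number $\theta_*<\infty$. Let $\theta:\R^2\to[0,\theta_*]$ be deterministic and constant on each square. Write $Z^{\eps,\theta}_{s,t}(\mu,\phi)$ for the pairing with $\phi$, at time $t$, of the solution of \eqref{eq:adm} with $a=\theta/L$ started from $\mu$ at time $s$. By the Feynman--Kac formula, $Z^{\eps,\theta}_{s,t}$ is a nonnegative random kernel with mean $G_{t-s}$. These kernels satisfy the Chapman--Kolmogorov equation and are independent over disjoint intervals. Applied to $\phi$ backward in time, they produce a solution of the same equation, driven by the time-reversed noise.

\begin{prop}\label{prop:linear}
Fix $t>0$ and $0\le\phi\in C_c^\infty(\R^2)$. There is a functional $\mathcal L$, not depending on the mollifier or on the $o(1)$ term in \eqref{eq:window}, such that
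\[
\E\exp\big\{-Z^{\eps,\theta_\eps}_{0,t}(\mu_\eps,\phi)\big\}\to\mathcal L(\mu,\theta)
\]
whenever $\theta_\eps\to\theta$ on each square and $0\le\mu_\eps\to\mu$ in $L^1(\e^{-|x|}\dif x)$.
\end{prop}

The proof uses an estimate on the effect of the noise during a short interval.

\begin{lem}\label{lem:gap}
Let $v$ be admissible, $h\le\bar\tau$ and $s+h\le T$. Let $\psi\ge0$ be a random function on $\R^2$ such that $(\psi,\mathcal F_s)$ is independent of the noise on $[s,s+h]$. Suppose that $\E\psi(x)\lesssim\e^{-|x|}$, and that $\|G_\rho*\psi(x)\|_{12}\lesssim(1+|\log\rho|)^6$ for $\rho\le1$. Then
\[
\|\langle v(s+h)-G_h*v(s),\psi\rangle\|_3\lesssim h^{2/5}.
\]
\end{lem}

\begin{proof}
After adjoining $\psi$ to $\mathcal F_s$, the pairing is a stochastic integral. Its quadratic variation is at most $\int_0^h\!\int(G_\rho*\psi)^2D(s+h-\rho,\cdot)\,\dif x\,\dif\rho$. Let $h_j=4^{-j}h$, and tile the region $\rho\in[h_{j+1},h_j]$ by boxes $B$ of size $h_{j+1}$, with spatial centers $x_B$. On $B$ we have $G_\rho*\psi\lesssim G_{2h_j}*\psi(x_B)$. So the contribution of $B$ has $L^{3/2}$ norm at most
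\[
C|B|\,\|[D]_B\|_3\,\|G_{2h_j}*\psi(x_B)\|_6^2\lesssim|B|\,|\log h_j|^{C}\,\e^{-2|x_B|/11}.
\]
Here we used \eqref{eq:bounds} with $p=6$, and interpolated $L^6$ between $L^1$ and $L^{12}$. The sum over all boxes is $O(h|\log h|^C)$, and the BDG inequality finishes the proof.
\end{proof}

By Corollary~\ref{cor:bounds}, the bounds required of $\psi$ hold for any forward or backward admissible solution with compactly supported data.

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Since the kernel is nonnegative with mean $G_t$, the left side is uniformly Lipschitz in the initial condition for the norm of $L^1(\e^{-|x|}\dif x)$. So we may assume that $\mu_\eps=\mu\in C_c^\infty$. Take two sequences of models, with $\eps\to0$ and with the same $\vartheta$ and the same limit $\theta$, driven by independent noises. We must show that the difference of their Laplace transforms tends to zero.

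\emph{Step 1: second moments.} Proposition~\ref{prop:twopoint} applies, by \eqref{eq:L2}. By \eqref{eq:flat}, $\E\ell-2\theta_\eps\E Y\to0$ boundedly, away from the edges of the squares. Thus $\bar\ell=2\theta\gamma$ for every subsequential limit. Since $\mathsf g$ is locally integrable and $\theta$ is bounded, \eqref{eq:volterra} then has only one bounded solution. Hence, for nonnegative $\mu',\phi'\in C_c^\infty$ and any time interval, $\E Z(\mu',\phi')^2$ has the same limit along both sequences.

\emph{Step 2: inserting gaps.} Let $h=t/n$ with $n$ large. Switch off the noise on the intervals $[(i-1)h,(i-1)h+h^3]$, $1\le i\le n$; this preserves admissibility. Doing so one interval at a time and using Lemma~\ref{lem:gap}, we change $Z_{0,t}(\mu,\phi)$ by $O(nh^{6/5})=O(h^{1/5})$ in $L^3$. The result is the composition
\[
\mu\,G_{h^3}Z_1G_{h^3}Z_2\cdots G_{h^3}Z_n\,\phi,\qquad Z_i=Z_{(i-1)h+h^3,\,ih}.
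\]
Let $Z_i'$ be the corresponding kernels of the second model. Let $\Phi_i$ be the composition that uses $Z_1,\dots,Z_i,Z'_{i+1},\dots,Z'_n$. Then
\[
\Phi_i=Z_i(\mu_i,\psi_i),\qquad\Phi_{i-1}=Z_i'(\mu_i,\psi_i),
\]
where $\mu_i$ and $\psi_i$ are continuous, nonnegative, and independent of $(Z_i,Z_i')$. Put $\bar\Phi_i=\langle G_{h-h^3}*\mu_i,\psi_i\rangle$. Apply Lemma~\ref{lem:gap} forward in time to the first model and backward in time to the second. This gives
\begin{equation}\label{eq:third}
\|\Phi_i-\bar\Phi_i\|_3+\|\Phi_{i-1}-\bar\Phi_i\|_3\lesssim h^{2/5}.
\end{equation}

\emph{Step 3: the exchange.} Keep $n$ fixed. The kernels $Z_i,Z_i'$ have fixed means, so they are tight as Radon measures on $\R^2\times\R^2$. Pass to a subsequence along which they converge in law. All of the compositions above then converge jointly in law. Indeed, cutting off the integration variables outside a large ball makes them continuous functionals of the kernels, and the $L^1$ error of the cutoff is uniformly small, since it is computed with heat kernels. By Fatou's lemma, \eqref{eq:third} holds for the limits.

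By Step 1 and the $L^3$ bounds, the limits of $Z_i(\mu',\phi')$ and $Z'_i(\mu',\phi')$ have the same first two moments for nonnegative $\mu',\phi'\in C_c^\infty$. By monotone convergence this extends to nonnegative continuous $\mu',\phi'$. So in the limit, conditionally on $(\mu_i,\psi_i)$, the variables $\Phi_i$ and $\Phi_{i-1}$ have the same mean $\bar\Phi_i$ and the same variance. A Taylor expansion about $\bar\Phi_i$ and \eqref{eq:third} give
\[
|\E\e^{-\Phi_i}-\E\e^{-\Phi_{i-1}}|\lesssim h^{6/5}.
\]
Summing over $i$ and recalling Step 2, the difference of the two Laplace transforms has limit superior $O(h^{1/5})$. Now let $n\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\emph{Tightness.} Let $\chi(x)=\exp\{-\frac12\sqrt{1+|x|^2}\}$. Since $|\Delta\chi|\lesssim\chi$, the process $\e^{-Ct}\langle v(t),\chi\rangle$ is a nonnegative supermartingale for every admissible $v$. The sets $\{\nu:\langle\nu,\chi\rangle\le c\}$ are compact in $\mathcal M$, so compact containment holds. For $0\le\phi\in C_c^\infty$ and small $h$, we have $|G_h*\phi-\phi|\lesssim hG_1$. Lemma~\ref{lem:gap} with $\psi=\phi$ and \eqref{eq:bounds} therefore give
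\[
\E|\langle v(s+h)-v(s),\phi\rangle|^3\lesssim h^{6/5}.
\]
The criteria of Kolmogorov and Jakubowski \cite{Jak86} show that $v_\eps$ is tight in $C([0,\infty),\mathcal M)$.

\emph{Convergence of the frozen process.} Fix $\tau$ as in Section~\ref{sec:freezing}. We show by induction on $i$ that $(\tilde v(0),\dots,\tilde v(i\tau))$ converges in law in $\mathcal M^{i+1}$, to a limit depending only on $\vartheta,\lambda,\mu,\tau$. For $i=0$ this is \eqref{eq:data}. Suppose it holds for $i$. Let $F$ be a bounded continuous function of this vector, let $0\le\phi\in C_c^\infty$, and let $h<\tau$.

The coefficient $\theta$ for the next step is given by \eqref{eq:theta}. It is bounded by $K^{7/8}$ and depends continuously on $\tilde v(i\tau)\in\mathcal M$. Let $\psi$ be the backward solution with this coefficient, run from $\phi$ at time $(i+1)\tau$ to time $i\tau+h$. Conditioning on $\mathcal F_{i\tau}$ shows that $\psi$ satisfies the hypotheses of Lemma~\ref{lem:gap}. Hence
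\[
\E\big[F\e^{-\langle\tilde v((i+1)\tau),\phi\rangle}\big]=\E\big[F\,\mathcal L_\eps(G_h*\tilde v(i\tau),\theta)\big]+O(h^{2/5}),
\]
where $\mathcal L_\eps(\mu',\theta')=\E\exp\{-Z^{\eps,\theta'}_{0,\tau-h}(\mu',\phi)\}$. The map $\nu\mapsto G_h*\nu$ is continuous from $\mathcal M$ to $L^1(\e^{-|x|}\dif x)$. By Skorokhod's representation and Proposition~\ref{prop:linear}, the expectation on the right converges as $\eps\downarrow0$. Letting $h\downarrow0$ shows that the left side converges too. Together with tightness, this completes the induction.

\emph{Conclusion.} Let $t_1,\dots,t_n$ be dyadic rationals and $0\le\phi_1,\dots,\phi_n\in C_c^\infty$. Put $\Psi(v)=\exp\{-\sum_i\langle v(t_i),\phi_i\rangle\}$. For all small $\tau$, the $t_i$ are grid times, so $\E\Psi(\tilde v_{\eps,\tau})$ converges as $\eps\downarrow0$. By Proposition~\ref{prop:freeze},
\[
\limsup_{\eps\downarrow0}|\E\Psi(v_\eps)-\E\Psi(\tilde v_{\eps,\tau})|\lesssim K(\tau)^{-1/36}.
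\]
Letting $\tau\downarrow0$, we see that $\E\Psi(v_\eps)$ converges, to a limit depending only on $\vartheta,\lambda,\mu$. These quantities determine a law on $C([0,\infty),\mathcal M)$, so the convergence follows from tightness.

For the first identity in \eqref{eq:scaling}, replace $(\eta_\eps,\mu_\eps)$ by $(\eta_\eps/c,c\mu_\eps)$, which leaves $u_\eps$ unchanged. For the second, note that $u_\eps(rt,\sqrt rx)$ solves \eqref{eq:spde} with the same $\beta$ and with correlation length $\eps/\sqrt r$. This change increases $L$ by $\frac{\log r}{4\pi}+o(1)$. \qed

\section{Proof of Theorem~\ref{thm:nonlinear}\label{sec:nonlinear}}

Take $\mu_\eps\equiv\alpha$. Then $v=v_\eps$ is stationary in space and satisfies \eqref{eq:damping} with $K_*=0$.

\emph{The third moment.} Since $G_\tau*v(t)(0)=M_\tau(t+\tau,0)$, Proposition~\ref{prop:triple} and \eqref{eq:incr} give
\[
\big|L^{-3}\E v(t,0)^3-K^{-3}\E(G_\tau*v(t)(0))^3\big|\lesssim K^{-1/18}.
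\]
As $\eps\downarrow0$, the second expectation converges to $\E(G_\tau*X_t(0))^3$, by Theorem~\ref{thm:main} and the moment bound of order $7/2$. Letting $\tau\downarrow0$, we find that $\mathcal T(t)$ exists and that $L^{-3}\E v(t,0)^3\to\mathcal T(t)$, boundedly on $(0,T]$.

Now let $t$ be small, and consider $v'=K(t)v/\alpha$. This process is admissible, starts from the constant $K(t)$, and satisfies \eqref{eq:damping} with the same $C_1$ once $K(t)\ge\alpha$. Apply Proposition~\ref{prop:moments} with $T=\bar\tau=t$. For $p\ge3$ and $\tau\le t$ it gives
\[
m(\tau)\lesssim K(t)\big(K/K(t)\big)^{(p-1)/2}\le K^{(p-1)/2}.
\]
The initial condition has zero oscillation, so Corollary~\ref{cor:bounds} holds for $v'$ with constants independent of $t$. Proposition~\ref{prop:triple} at the scale $\tau=t$, where $M'_t=K(t)$, now gives $L^{-3}\E v'(t,0)^3=1+O(K(t)^{-1/18})$. Hence $\mathcal T(t)\sim\alpha^3K(t)^{-3}$.

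\emph{The variance.} Write $v_\pm=v(t,x\pm\frac h2)$. Then
\[
P_h-\beta^{-2}\Sigma_h=v_+v_-\big(\mathsf a(v_+)+\mathsf a(v_-)-\mathsf a(v_+)\mathsf a(v_-)\big),
\]
which has bounded expectation by \eqref{eq:bounds}. By \eqref{eq:incr}, $\|v_\pm-v(t,x)\|_3\lesssim L^{1/2}(1+|h|/\eps)$. Together with \eqref{eq:UI}, this shows that
\[
\E\ell(t,x)=2\lambda L^{-3}\E v(t,x)^3+o(1)\to2\lambda\mathcal T(t).
\]
Proposition~\ref{prop:twopoint} and uniform integrability yield \eqref{eq:variance}.

\emph{Nonlinearity.} Let $\lambda>0$. The function $\mathcal T$ is determined by the law of $X$, and so is $\gamma$, by the first formula in \eqref{eq:variance}. If $X/\alpha$ had the same law for two values of $\alpha$, then $\gamma/\alpha^2$ would agree for these values. By \eqref{eq:logeq}, so would $\mathcal T/\alpha^2$. This contradicts $\mathcal T(t)\sim\alpha^3K(t)^{-3}$.

Finally, suppose that $X$ has the law of $X^{\vartheta',0,\alpha}$. Then $\gamma$ satisfies both
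\[
(\mathcal A-\vartheta)\gamma=\alpha^2-2\lambda\mathcal T\qquad\text{and}\qquad(\mathcal A-\vartheta')\gamma=\alpha^2,
\]
so that $2\lambda\mathcal T=(\vartheta-\vartheta')\gamma$ almost everywhere. By the second equation and Karamata's Tauberian theorem, $\gamma(t)\sim\alpha^2/K(t)$ as $t\downarrow0$. This is incompatible with $\mathcal T(t)\sim\alpha^3K(t)^{-3}$, whatever the value of $\vartheta'$. \qed

\end{document}
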